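# Approximating the Geometric Edit Distance within a Polylogarithmic Factor in Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** The geometric edit distance (GED) of two point sequences is the least cost of an order-preserving matching that pays for the distance between matched points and for every unmatched point. Fox and Li approximated it within a factor $O(\sqrt n)$ in $O(n\log^2 n)$ time. We give a randomized $O(n)$ time algorithm that approximates it within a factor $\log^{O(1)} n$, for arbitrary sequences in Euclidean space of constant dimension. For large distances, we obtain the same ratio in strongly sublinear time. Both algorithms are Monte Carlo and succeed with high probability.

## 1 Introduction

Trajectories and time series are often compared by aligning their points in order. Geometric edit distance, introduced by Agarwal *et al.* [1], allows an alignment to discard outliers at a fixed price and measures the remaining error geometrically. Computing it takes nearly quadratic time with known methods. Fox and Li [14] asked how well it can be approximated in near-linear time, and that question is our subject.

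**Problem statement.** Let $X=\langle x_1,x_2,\dots\rangle$ and $Y=\langle y_1,y_2,\dots\rangle$ be finite point sequences. A *monotone matching* is a set of index pairs $(i_1,j_1),\dots,(i_r,j_r)$ that increase strictly in both coordinates. Points in no pair are *gap points*. We scale the input so that the gap penalty is 1.

**Definition 1.** The geometric edit distance is
$$d(X,Y)=\min_{\mathcal M}\Big(\sum_{(i,j)\in\mathcal M}\operatorname{dist}(x_i,y_j)+\#\{\text{gap points of }\mathcal M\}\Big),$$
where $\mathcal M$ ranges over monotone matchings and $\operatorname{dist}$ is Euclidean distance.

Points at pairwise distance at least 2 behave like distinct letters. Hence string edit distance with insertions and deletions is a special case.

**Prior work.** Dynamic programming computes GED in $O(n^2)$ time. Gold and Sharir [15] obtained a slightly subquadratic bound in polyhedral metrics, and a strongly subquadratic exact algorithm would refute the Orthogonal Vectors Hypothesis [5, 8].

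Agarwal *et al.* [1] gave approximation schemes for well-behaved sequences. For arbitrary sequences, Fox and Li [14] gave an $O(\sqrt n)$-approximation in $O(n\log^2n)$ time. They also gave a tradeoff between ratio and time, as did Kuszmaul [17] for general metrics. Mader, Tavasoli, and Wang [19] recently obtained a $(3+\varepsilon)$-approximation for general metrics in strongly subquadratic time. Das, Kipouridis, and Kociumaka [13] reached that ratio in $\tilde O(n^{1.6})$ time; see also Gorbachev [16].

More is known for strings. Batu, Ergün, and Sahinalp [6] achieved ratio $n^{1/3+o(1)}$ in near-linear time, and Andoni and Onak [4] achieved $2^{\tilde O(\sqrt{\log n})}$ in $n^{1+o(1)}$ time. In $n^{1+\varepsilon}$ time, Andoni, Krauthgamer, and Onak [2] achieved $(\log n)^{O(1/\varepsilon)}$, and Andoni and Nosatzki [3] achieved a constant depending on $\varepsilon$. A recent preprint of OpenAI [20] gives a $(1+\varepsilon)$-approximation for unit costs in $n^{1+o(1)}$ time. None of these polylogarithmic or constant ratios comes with an $O(n\operatorname{polylog}n)$ time bound. Within that bound, the best published ratio for GED that we know of is still $O(\sqrt n)$.

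**Our results.** We reduce this ratio to a polylogarithm and the running time to $O(n)$. We use a real RAM with the floor function. "With high probability" means with probability $1-n^{-\Omega(1)}$. We work in the plane, since a larger constant dimension changes only constants and hidden logarithmic factors. We also assume equal lengths. Otherwise, we truncate the longer sequence and add the length difference to the answer, which loses a factor of at most 3.

**Theorem 1.** *Given point sequences $P$ and $Q$ in $\mathbb R^2$ with $n$ points each, a randomized $O(n)$ time algorithm computes a number $U$ such that, with high probability,*
$$d(P,Q)\le U\le \log^{O(1)}n\cdot d(P,Q).$$

Distances below $n^{0.47}$ are handled by sliding along diagonals of the dynamic programming matrix. We implement the slides by sampling, without tracing them point by point. Section 2 derives Theorem 1 from this procedure and the following test for larger distances.

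**Theorem 2.** *Given random access to $P$ and $Q$ and an integer $K\in[n^{0.47},4n]$, a randomized $O(n^{1-1/250})$ time algorithm computes a number $U$ with the following properties, with high probability. We have $U\ge d(P,Q)$, and if $d(P,Q)\le K$, then $U\le \log^{O(1)}n\cdot K$.*

The test uses the shift tree of Andoni, Krauthgamer, and Onak [2], whose running time exceeds linear by a small power of $n$. We recover that power by estimating the distance between two windows of $w=n^{\Omega(1)}$ points in far less than $w$ time. The main ingredient is an index whose error grows *additively* over the $\log w$ levels of a window. The index is too expensive to build for either whole input. We therefore apply the shift tree twice, in opposite directions, so that only small parts of $P$ and $Q$ reach the index.

The results have two limitations. The exponent in the ratio is very large: it is 2201 with our unoptimized parameters. Also, unlike the algorithms of [14], ours return an estimate and not a matching. We do not settle whether a constant ratio is possible in near-linear time.

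Section 3 proves Theorem 2. Sections 4, 5, and 6 supply the index, the shift tree, and the slides.

## 2 Polylogarithmic Approximation for GED

Let $\nu=\lceil\lg n\rceil$, and let $\tilde O$ hide powers of $\nu$. We assume $n$ exceeds a sufficiently large constant. A probability is *negligible* if it is $n^{-\omega(1)}$.

We extend $P$ and $Q$ in both directions by copies of the origin. For an interval $I$ of integers, $X[I]$ is the *window* of $X$ with indices in $I$.

**Observation 1.** *GED has the following properties.*

(a) *It satisfies the triangle inequality, and $\big||X|-|Y|\big|\le d(X,Y)\le |X|+|Y|$.*

(b) *$d(XX',YY')\le d(X,Y)+d(X',Y')$.*

(c) *For every partition $X=X_1\cdots X_r$, there is a partition $Y=Y_1\cdots Y_r$, possibly with empty parts, such that $\sum_i d(X_i,Y_i)=d(X,Y)$.*

(d) *$d(Y[I+s],Y[I+s'])\le2|s-s'|$.*

(e) *If $|X|=|Y|$, then $d(X,Y)\le\sum_i\min\{2,\operatorname{dist}(x_i,y_i)\}$. If also $d(X,Y)<2$, then $d(X,Y)=\sum_i\operatorname{dist}(x_i,y_i)$.*

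*Proof.* For the triangle inequality, compose two matchings, and charge each new gap point to its former partner in the middle sequence. For (b) and (c), concatenate or cut optimal matchings. For (d), match the common indices. For (e), replace each pair at distance more than 2 by two gap points, and note that equal lengths force an even number of gap points. ∎

A *segment* is a list of pairs $(x_i,y_{i+h})$ with $h$ fixed and $i$ ranging over an interval. Its *weight* is the sum of the distances of its pairs. Its *capped weight* is the same sum with each term capped at 2. We prove the next two lemmas in Section 6.

**Lemma 1 (segment test).** *Let two sequences have total length $N=O(n)$, and let $n^{-2}\le\tau\le\nu^{12}$. We can build a structure that accepts or rejects any segment in $\tilde O(1)$ time. Except with negligible probability, it accepts all segments of weight at most $\tau$ and rejects all segments of capped weight more than $\nu^5\tau$. The construction takes $O(\nu^6N/\sqrt{\max\{1,\tau\}})$ time, plus $\tilde O(\sqrt N)$ expected time.*

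**Lemma 2 (slides).** *Suppose we have a correct segment test with $\tau\ge2$. Let $X$ and $Y$ be windows of length $m$ in its two sequences, where $Y$ is followed by at least $m$ more points. For $t\ge1$, a procedure $\mathrm{SLIDE}(X,Y,t)$ returns a value $U\in[d(X,Y),\infty]$ in $\tilde O(t^2)$ time. If $d(X,Y)\le t$, then $U\le(2d(X,Y)+1)(1+\nu^5\tau)$.*

Write $\mathrm{GAP}(P,Q,K)$ for the algorithm of Theorem 2, and let $K_0=\lceil n^{0.47}\rceil$.

> **Algorithm 1: polylogarithmic approximation for GED**
> 1. If $\sum_i\operatorname{dist}(p_i,q_i)<2$, return this sum.
> 2. Build the segment test for $P[1..n]$ and $Q[1..2n]$ with $\tau=\nu^{12}$.
> 3. Compute $\mathrm{SLIDE}(P,Q,K_0)$.
> 4. Compute $\mathrm{GAP}(P,Q,K)$ for each $K=K_0,2K_0,4K_0,\dots$ up to $4n$.
> 5. Return the least value from steps 3 and 4.

### 2.1 Time complexity

Steps 1 and 2 take $O(n)$ time. We abort if the random part of step 2 takes more than $n$ time, which has probability $n^{-\Omega(1)}$ by Markov's inequality. Step 3 takes $\tilde O(n^{0.94})$ time, and step 4 takes $\tilde O(n^{1-1/250})$ time. The total is $O(n)$.

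### 2.2 Approximation ratio

Let $k=d(P,Q)$. By Observation 1(e), either step 1 returns $k$ or $k\ge2$. With high probability, all values in steps 3 and 4 are at least $k$. If $2\le k\le K_0$, step 3 gives $O(\nu^{17}k)$. If $k>K_0$, then some guess satisfies $k\le K<2k$, because $k\le2n$. That guess gives $\log^{O(1)}n\cdot k$. Theorem 1 therefore follows from Theorem 2.

## 3 Sublinear-Time Test for Large GED

The test uses two subroutines as black boxes. Set
$$B=\nu^{2200},\qquad G=B\nu,\qquad F=\nu^5n^{1/440}.$$

The first subroutine estimates $d(X[1..m],Y[1..m])$ for sequences $X,Y$ indexed by all integers. It cuts $[1..m]$ into at most $n$ *blocks* of a common length $\ell$. For an interval $J$ and an integer shift $s$, write
$$c(J,s)=d(X[J],Y[J+s]).$$

**Lemma 3 (shift tree).** *Let $1\le K\le4n$ be an integer, and let $1\le\alpha=\tilde O(1)$. There is a procedure $\mathrm{TREE}$ with the following properties.*

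1. *Without examining $X$ or $Y$, it draws an accuracy $a_J\ge n^{-3/2}$ for each block $J$. For every $x>0$, we have $\Pr[a_J<x]\le xF/K$. A block is* active *if $a_J<2\ell$.*
2. *For each active block $J$, it requests values $g(J,s)$ for a set of shifts $|s|\le K$ determined by $a_J$. The expected number of requests, and the expected time spent outside them, are $\tilde O(Fm/\ell)$.*
3. *Except with negligible probability, the following holds whenever all answers satisfy*
$$c(J,s)\le g(J,s)\le\alpha\, c(J,s)+a_J/2.\tag{1}$$
*The output $U$ is at least $c([1..m],0)$. If $c([1..m],0)\le K$, then $U\le12(\alpha+G)K$.*

The second subroutine compares one short sequence with many others.

**Lemma 4 (window index).** *Let $2\le w\le n$ be a power of two. We can preprocess $N=O(n)$ sequences of length $w$ in $\tilde O(Nw^9)$ time. A query sequence $v$ of length $w$, chosen independently of the index's random choices, can be processed in $\tilde O(w^{19}+N/w)$ expected time. Afterward, for any indexed sequence $u$, we can report in $O(1)$ time a value between $d(u,v)$ and $(4\lg w+7)\,d(u,v)$.*

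### 3.1 Why one tree is not enough

With blocks of length $w$, TREE makes only $\tilde O(Fn/w)$ requests, which is sublinear when $w$ is much larger than $F$. It is natural to answer them by indexing the windows of $Q$ and querying with the active blocks of $P$. However, TREE samples only its first sequence. We would have to index windows throughout $Q$, at a cost of $w^9$ each.

Instead, an outer tree with long blocks selects a small part of $P$, and we index that part. Each outer request is answered by an inner tree with the two sequences exchanged. The inner tree selects a few short blocks of $Q$ to serve as queries.

### 3.2 The algorithm

Let $w$ be the power of two with $w\le n^{1/110}<2w$. Set
$$t=w^{20},\qquad L=w^{41},\qquad \alpha=48G,\qquad n'=L\lceil n/L\rceil.$$
Then $F=\tilde O(w^{1/4})$ and $K\ge w^{51}$. We call an outer block *fine* if $a_J<2\alpha t$. Every fine block is active.

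> **Algorithm 2: $\mathrm{GAP}(P,Q,K)$**
> 1. Start TREE on $P[1..n']$ and $Q[1..n']$, with block length $L$, bound $K$, and factor $\alpha$.
> 2. For each active block $J$, each $K'\in\{t,2t,4t,\dots,2L\}$, and each integer $j$ such that $[jK',(j+1)K')$ meets $J$, build a window index. It contains the $3K'$ windows of $P$ of length $w$ that start in $[(j-1)K',(j+2)K')$.
> 3. For each fine block $J$ and each power of two $\tau\in[n^{-2},2]$, build a segment test. Its sequences are $P[J]$ and the part of $Q$ with indices within $K+L$ of $J$.
> 4. Answer each request $(J,s)$ with the minimum of the following values.
>    - (i) For each $K'$, the output of an inner TREE on $Q[J+s]$ and $P[J]$, with block length $w$, bound $K'$, and factor $G$.
>    - (ii) If $J$ is fine, $\mathrm{SLIDE}(P[J],Q[J+s],t)$, using $\tau=2$.
>    - (iii) If $J$ is fine, $\nu^5\tau$ for each $\tau$ whose test accepts the segment pairing $P[J]$ with $Q[J+s]$.
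> 5. Return the output of the outer tree plus $2L$.

In (i), we number the points of $Q[J+s]$ by the indices in $J$, and the second sequence is all of $P$. Suppose an active inner block starts in $[jK',(j+1)K')$. All of its requests concern windows of $P$ that start within $K'$ of that position, so they belong to one index from step 2. We query that index once with the block and read off all the answers. All trees, indices, and segment tests use independent randomness.

### 3.3 Time complexity

The expected number of active outer blocks is at most $(n'/L)\cdot 2LF/K=O(Fn/K)$. For each such block, step 2 indexes $\tilde O(L)$ windows. Step 2 therefore takes expected time
$$\tilde O(Fn\,Lw^9/K)=\tilde O(Fn/w).$$

The expected number of fine blocks is $\tilde O((n/L)\,tF/K)$, and each takes $\tilde O(K)$ time in step 3. The total is $\tilde O(Fn/w^{21})$.

Now fix the outer accuracies, a request $(J,s)$, and a value $K'$. The inner tree takes $\tilde O(FL/w)$ expected time and has at most $2FL/K'$ active blocks in expectation. Their index queries take expected time
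$$\tilde O\Big(\frac{FL}{K'}\Big(w^{19}+\frac{K'}{w}\Big)\Big)=\tilde O(FL/w),$$
because $K'\ge w^{20}$. Items (ii) and (iii) take $\tilde O(t^2)=\tilde O(L/w)$ time. Thus each outer request takes $\tilde O(FL/w)$ expected time.

There are $\tilde O(Fn/L)$ outer requests in expectation, so the total expected time is
$$\tilde O(F^2n/w)=\tilde O(n/\sqrt w)=\tilde O(n^{1-1/220}).$$
We abort after $n^{1-1/250}$ steps. By Markov's inequality, this happens with probability $n^{-\Omega(1)}$.

### 3.4 Proof of correctness

There are polynomially many trees and segment tests, so we may assume that all their guarantees hold.

**Lemma 5.** *Every answer in step 4 satisfies (1).*

*Proof.* Write $c=d(P[J],Q[J+s])$, and let $g$ be the answer. By Lemma 4, the requests of each inner tree are answered within a factor $4\lg w+7\le G$. Lemma 3 then shows that the values in (i) are at least $c$. So is the value in (ii), by Lemma 2. So are the values in (iii), by Lemma 1 and Observation 1(e). Hence $g\ge c$.

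Since $c\le2L$, some guess satisfies $c\le K'\le2\max\{c,t\}$. For this guess, (i) gives
$$g\le24GK'\le\alpha\max\{c,t\}.$$
This proves (1) if $c\ge t$. It also proves (1) if $J$ is not fine, because then $\alpha t\le a_J/2$.

Suppose that $J$ is fine and $c<t$. If $c\ge2$, then (ii) gives $g\le(2c+1)(1+2\nu^5)\le\alpha c$. If $c<2$, then the segment in (iii) has weight exactly $c$. It is accepted for some $\tau\le2\max\{c,n^{-2}\}$, so
$$g\le2\nu^5c+2\nu^5n^{-2}\le\alpha c+a_J/2.\qquad∎$$

Let $k=d(P,Q)$ and $k'=d(P[1..n'],Q[1..n'])$. Observation 1(a) and (b) give $k'\le k\le k'+2L$. By Lemmas 3 and 5, Algorithm 2 returns at least $k$. If $k\le K$, it returns at most
$$12(\alpha+G)K+2L\le600\,\nu^{2201}K.$$
This proves Theorem 2.

## 4 The Window Index

We now prove Lemma 4. A query computes exact distances to a small part of the data and uses sampled representatives for the rest. This division follows the distance oracles of Thorup and Zwick [21] and the dense and sparse cases of Chakraborty *et al.* [10].

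Two further choices control the error. A representative is a concatenation of representatives from the level below, so the data fall into few buckets. Distances to representatives are computed exactly at every level, so earlier errors are carried forward without being multiplied.

### 4.1 Construction

Let $D=w^7$. For $0\le i\le\lg w$, cut each indexed sequence into *pieces* of length $2^i$, and call these the pieces of level $i$. Equal pieces in different positions are counted separately. We process the levels in increasing order, giving each piece $b$ a *code* $\hat z(b)$ and a *center* $z(b)$.

1. At level 0, the code of a piece is the piece itself. At higher levels, if $b$ has halves $b'$ and $b''$, its code is the concatenation $z(b')z(b'')$.
2. Sample $D$ pieces of the level uniformly and independently. Their codes are the *words* of the level.
3. For each piece $b$, let $z(b)$ be a word minimizing $d(b,z(b))$. Store $\rho(b)=d(b,z(b))$.

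At each level $i\ge1$, we group the pieces by code into at most $D^2$ buckets. We store the pieces of level 0, which are points, in a range tree [7].

Step 3 uses the quadratic dynamic program. For each indexed sequence, it takes time
$$\sum_i (w/2^i)\cdot D\cdot O(4^i)=O(w^9).$$
The total preprocessing time is $\tilde O(Nw^9)$.

### 4.2 Queries

Given $v$, we *list* some of the pieces.

- At level 0, consider each point $q$ of $v$, and let $r$ be its Euclidean distance to the nearest word. List the points in the open axis-parallel square with center $q$ and side length $\sqrt2\,r$. All of them are at distance less than $r$ from $q$.
- At each level $i\ge1$, consider each window $y$ of $v$, including the empty window. Let $r$ be the minimum of $d(y,z)$ over the words $z$ of the level. List every piece $b$ with $d(y,\hat z(b))<r$. This needs one distance computation per bucket.

For each indexed sequence $u$ that contains a listed piece, we compute $d(u,v)$ exactly and store it with a time stamp. We also compute $d(z,v)$ for every word $z$ of the top level. For any other indexed sequence $u$, the estimate is
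$$\rho(u)+d(z(u),v).\tag{2}$$

### 4.3 Time complexity

Fix a level, the words of all lower levels, and one point $q$ or window $y$. Sort the $T\le Nw$ pieces of the level by the distance of their codes from it. The piece of rank $j$ can be listed only if none of the first $j$ pieces was sampled. The expected number of listed pieces is therefore at most
$$\sum_{j=1}^T(1-j/T)^D\le T/D.$$

There are at most $w$ levels and at most $w^2$ choices of $q$ or $y$. Each listed piece causes at most $O(w^2)$ work. The expected cost of the listed pieces is thus $O(Nw^6/D)=O(N/w)$. The remaining work is $\tilde O(w\cdot w^2\cdot D^2\cdot w^2)=\tilde O(w^{19})$.

### 4.4 Approximation ratio

Fix an indexed sequence $u$ with no listed piece. Apply Observation 1(c) to the partition of $u$ into single points, obtaining a partition of $v$. For a piece $b$ of $u$, let $y_b$ be the concatenation of the corresponding parts of $v$. Let $k_b$ be the sum of the distances between the points of $b$ and their parts. Then $d(b,y_b)\le k_b$ and $k_u=d(u,v)$. If $b$ has halves $b'$ and $b''$, then $k_b=k_{b'}+k_{b''}$.

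**Lemma 6.** *Every piece $b$ of $u$ at level $i$ satisfies $\rho(b)\le(2i+3)k_b$.*

*Proof.* We use induction on $i$. At level 0, we always have $\rho(b)\le2$, so we may assume $k_b<1$. Then $y_b$ is a single point $q$, and $k_b=\operatorname{dist}(b,q)$. Because $b$ was not listed, the word nearest to $q$ is at distance $r\le\sqrt2\,k_b$ from $q$. Therefore $\rho(b)\le k_b+r\le3k_b$.

Now let $i\ge1$. Because $b$ was not listed for $y_b$, some word $z$ satisfies $d(y_b,z)\le d(y_b,\hat z(b))$. Two uses of the triangle inequality, followed by Observation 1(b), give
$$
\begin{aligned}
\rho(b)\le d(b,z)&\le d(b,y_b)+d(y_b,\hat z(b))\\
&\le 2d(b,y_b)+d(b,\hat z(b))\\
&\le 2k_b+\rho(b')+\rho(b'').
\end{aligned}
$$
By induction, the last expression is at most $2k_b+(2i+1)k_b$. ∎

By the triangle inequality, the estimate (2) lies between $d(u,v)$ and $d(u,v)+2\rho(u)$. By Lemma 6, the latter is at most $(4\lg w+7)\,d(u,v)$. This proves Lemma 4.

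## 5 The Shift Tree

The tree and the precision sampling in this section are due to Andoni, Krauthgamer, and Onak [2]. We use the threshold form of the sampling and its analysis from [20, Section 3]. Bringmann *et al.* [9] combined the same tree with preprocessing to obtain sublinear query times for strings. We give a full proof of Lemma 3 because we need long leaves, real costs, approximate answers, and rounded shifts.

### 5.1 The procedure

Build a tree whose leaves are the blocks by repeatedly grouping up to $B$ consecutive nodes. We identify a node with the union of its blocks. The height $H$ is at most $1+\log_B n\le\nu$. Set $\lambda=1/(4\nu)$ and $M=\nu^3$.

The root has accuracy $K$. Suppose an internal node $v$ has accuracy $a_v$, and put $\mu_v=a_v/M$. Each child $u$ independently draws $R_u$ uniformly from $\{1,\dots,B\}$. Its threshold and accuracy are
$$\theta_u=\mu_vR_u/B,\qquad a_u=\lambda\theta_u.$$
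Define the nondecreasing function
$$\varphi_u(x)=\begin{cases}\max\{x,\mu_v\}&\text{if }x\ge\theta_u,\\0&\text{otherwise.}\end{cases}$$

For every node $v$, let $\eta_v=a_v/(16(\alpha+B))$. Let $S_v$ be the set of multiples of $\max\{1,\lfloor\eta_v\rfloor\}$ in $[-K,K]$. Every integer in $[-K,K]$ is within $\eta_v$ of an element of $S_v$.

We define $e_v(s)$ for $s\in S_v$ from the leaves upward. It is $g(v,s)$ at an active leaf and 0 at an inactive leaf. At an internal node,
$$e_v(s)=\sum_{u\text{ child of }v}\varphi_u(E_u(s)),\qquad\text{where}\quad E_u(s)=\min_{s'\in S_u}\big(e_u(s')+2|s-s'|\big).$$
The function $E$ is defined in the same way at the root. The output is $U=2(E_{\mathrm{root}}(0)+K)$.

### 5.2 Time complexity

For a child $u$ of $v$, the ratio $a_v/a_u$ is independent of $a_v$. Its expectation is $(M/\lambda)\sum_{j\le B}1/j\le\nu^5$. Hence every node satisfies
$$\mathbb E[K/a_v]\le\nu^{5H}\le F.$$
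Markov's inequality gives $\Pr[a_v<x]\le xF/K$. In addition, we always have
$$a_v\ge(\lambda/(MB))^H\ge1/(FBn)\ge n^{-3/2}.$$

Since $|S_v|=\tilde O(1+K/a_v)$, we have $\mathbb E|S_v|=\tilde O(F)$. One sweep in each direction over $S_u\cup S_v$ computes $E_u$ on all of $S_v$. Summing over the $\tilde O(m/\ell)$ nodes proves parts 1 and 2 of Lemma 3.

### 5.3 Approximation ratio

**Lemma 7.** *Fix an internal node $v$, its accuracy $a_v$, and a number $x_u\ge0$ for each child $u$. Let $V=\sum_ux_u$. Except with negligible probability, the following hold for all numbers $\hat x_u$.*

1. *If $\hat x_u\ge x_u-a_u$ for all $u$, then $\sum_u\varphi_u(\hat x_u)\ge\frac{1-\lambda}{1+\lambda}V-a_v/2$.*
2. *If $\hat x_u\le x_u+a_u$ for all $u$, then $\sum_u\varphi_u(\hat x_u)\le\frac{1+\lambda}{1-\lambda}V+a_v/2$.*

*Proof.* First consider $Z=\sum_u\varphi_u(x_u)$. If $x_u\ge\mu_v$, its term equals $x_u$. Otherwise, its term is $\mu_v$ times a Bernoulli variable with mean $\lfloor Bx_u/\mu_v\rfloor/B$. Thus $V-\mu_v\le\mathbb EZ\le V$, and $Z/\mu_v$ has variance at most $V/\mu_v$.

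Let $\xi=\lambda V/\mu_v+M/4$, so that $\xi^2\ge\lambda MV/\mu_v$. Bernstein's inequality gives
$$\Pr\big[|Z-\mathbb EZ|>\mu_v\xi\big]\le2\exp\big(-\min\{\lambda M/4,\ 3M/16\}\big),$$
which is negligible. Outside this event, $|Z-V|\le\lambda V+a_v/2$. We apply this bound to the two fixed lists $x_u/(1+\lambda)$ and $x_u/(1-\lambda)$.

Suppose $\hat x_u\ge x_u-\lambda\theta_u$. If $x_u/(1+\lambda)\ge\theta_u$, then $\hat x_u\ge x_u/(1+\lambda)$. Otherwise, $\varphi_u(x_u/(1+\lambda))=0$. In both cases $\varphi_u(\hat x_u)\ge\varphi_u(x_u/(1+\lambda))$, which proves part 1.

Suppose $\hat x_u\le x_u+\lambda\theta_u$. If $\hat x_u\ge\theta_u$, then $\hat x_u\le x_u/(1-\lambda)$. Otherwise, $\varphi_u(\hat x_u)=0$. In both cases $\varphi_u(\hat x_u)\le\varphi_u(x_u/(1-\lambda))$, which proves part 2. ∎

For a node $v$ of height $j$, let $f_v=((1+\lambda)/(1-\lambda))^j$. Then $1\le f_v\le2$. Below, we apply Lemma 7 to two lists for each internal node and each integer shift in $[-K,K]$. These lists depend only on $X$ and $Y$, so a union bound covers all applications.

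**Lower bound.** We prove by induction that, for every integer $|s|\le K$,
$$E_v(s)\ge c(v,s)/f_v-a_v.\tag{3}$$
By Observation 1(a) and (d), we have $c(v,s)\le c(v,s')+2|s-s'|$. It therefore suffices to prove the same inequality for $e_v$ on $S_v$.

At an active leaf, it follows from (1). At an inactive leaf, it follows from $c(v,s)\le2\ell\le a_v$. At an internal node, apply part 1 of Lemma 7 with $x_u=c(u,s)/f_u$, and use $\sum_uc(u,s)\ge c(v,s)$. This proves (3). At the root, (3) gives $U\ge c([1..m],0)$.

**Upper bound.** Suppose $k=c([1..m],0)\le K$. Use Observation 1(c) to split $Y[1..m]$ into one part $Y_J$ for each block $J$. For a node $v$, let $k_v$ be the sum of $d(X[J],Y_J)$ over its blocks. Let $s_v$ be the total length of the parts belonging to blocks before $v$, minus the total length of those blocks.

Observation 1(a) gives $|s_v|\le k\le K$, and it gives $|s_u-s_v|\le k_v$ for every child $u$ of $v$. For a leaf $J$, the windows $Y_J$ and $Y[J+s_J]$ start at the same position, and their lengths differ by at most $k_J$. Hence $c(J,s_J)\le2k_J$.

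Define $A_J=2\alpha k_J$ at a leaf and $A_v=\sum_u(A_u+2|s_u-s_v|)$ at an internal node. Each level adds at most $2Bk$, so $A_{\mathrm{root}}\le2(\alpha+G)k$. We prove by induction that, for every integer $|s|\le K$,
$$E_v(s)\le f_v\big(A_v+2|s-s_v|\big)+a_v.\tag{4}$$

Choose $s'\in S_v$ within $\eta_v$ of $s_v$. At a leaf, (1) gives
$$e_v(s')\le A_v+2\alpha\eta_v+a_v/2.$$
At an internal node, apply part 2 of Lemma 7 with $x_u=f_u(A_u+2|s'-s_u|)$. It gives
$$e_v(s')\le f_vA_v+4B\eta_v+a_v/2.$$
In both cases, $E_v(s)\le e_v(s')+2|s-s_v|+2\eta_v$. The terms containing $\eta_v$ sum to at most $a_v/2$, which proves (4).

At the root, $s_v=0$, so $U\le2(2A_{\mathrm{root}}+2K)\le12(\alpha+G)K$. This completes the proof of Lemma 3.

## 6 Sliding Along Diagonals

Fox and Li [14] adapted the furthest-reaching method for strings [12, 18] by allowing each slide to accumulate a bounded distance. Their slides take longer as the grid becomes finer. We remove this dependence by sampling more sparsely at finer scales. Sampling residue classes modulo random primes is a device also used for Hamming distance by Chan *et al.* [11].

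### 6.1 Proof of Lemma 1

Use the scales $\sigma=1,1/2,1/4,\dots$, ending at the first one that is at most $\tau/(2N)$. There are $O(\nu)$ scales. For each, let $\Pi=\nu^3\tau/\sigma$, and prepare $\nu^4$ independent *trials*.

A trial consists of three random choices:

- a randomly shifted grid with side length $\sigma$;
- a uniformly random prime $\pi\in[\Pi,2\Pi]$, except that $\pi=1$ if $\Pi<1$;
- a uniformly random residue $r$ modulo $\pi$.

The grid separates points $p$ and $q$ with probability at most $2\operatorname{dist}(p,q)/\sigma$ [14, Lemma 1]. It always separates them if $\operatorname{dist}(p,q)\ge2\sigma$.

Let $z=\lceil\sqrt\pi\rceil$. From the first sequence, extract the index classes $r+a$ modulo $\pi$ for $0\le a<z$. From the second, extract the classes $r+jz$ for $0\le j\le z$. Replace each extracted point by the name of its grid cell, so that each class becomes a string. After sorting the names, a suffix tree with lowest common ancestor queries lets us compare any two substrings in constant time [12].

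Consider a segment with offset $h$. Let $h'=h\bmod\pi$, $j=\lceil h'/z\rceil$, and $a=jz-h'$. The trial *samples* the pairs whose first index is congruent to $r+a$. Their second indices are congruent to $r+jz$, so both classes were extracted. The trial *fires* if its grid separates a sampled pair, which takes one substring comparison to check. We reject the segment if at least $\nu^{3/2}$ trials fire at some scale.

**Time.** A trial extracts $O(N/\sqrt\pi+\sqrt\pi)$ points and spends $O(\nu)$ time on each. We have $\max\{1,\tau\}\le\pi=\tilde O(N)$. A random prime is found by rejection sampling and trial division in $\tilde O(\sqrt N)$ expected time. Summing over the $O(\nu^5)$ trials gives the stated construction time.

**Small weight.** Given $\pi$, each pair is sampled with probability $1/\pi\le1/\Pi$. If the weight is at most $\tau$, a trial therefore fires with probability at most $2\tau/(\Pi\sigma)=2/\nu^3$. The expected number of firings at a scale is at most $2\nu$. By a Chernoff bound, rejection has negligible probability.

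**Large capped weight.** Let $m_\sigma$ count the pairs at distance at least $2\sigma$. The capped weight is at most $\tau+\sum_\sigma4\sigma m_\sigma$. If it exceeds $\nu^5\tau$, then some scale has $m_\sigma\ge\lceil\Pi\rceil$. If $\Pi<1$, every trial at that scale fires.

Otherwise, fix $\lceil\Pi\rceil$ of these pairs, and let $Z$ count how many a trial samples. Then $1/2\le\mathbb EZ\le2$. Two distinct pairs can both be sampled only if $\pi$ divides the difference of their indices. That difference has $O(\nu)$ prime divisors, while $[\Pi,2\Pi]$ contains $\Omega(\Pi/\nu)$ primes. Both pairs are thus sampled with probability $O(\nu^2/\Pi^2)$, and $\mathbb EZ^2=O(\nu^2)$. It follows that
$$\Pr[Z>0]\ge(\mathbb EZ)^2/\mathbb EZ^2=\Omega(\nu^{-2}).$$
The expected number of firings at this scale is $\Omega(\nu^2)$, so acceptance has negligible probability.

A union bound over the $O(N^3)$ segments proves Lemma 1.

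### 6.2 Proof of Lemma 2

Let $(i,h)$ denote the pair of prefixes $X[1..i]$ and $Y[1..i+h]$, where $Y$ continues past its end if necessary. Binary search with the segment test finds a row $i'=\operatorname{slide}(i,h)\in[i,m]$ with two properties:

- the segment on diagonal $h$ in rows $i+1,\dots,i'$ has capped weight at most $\nu^5\tau$;
- either $i'=m$, or the segment in rows $i+1,\dots,i'+1$ has weight more than $\tau$.

The search only maintains one accepted endpoint and one rejected endpoint, so it does not require the answers to be monotone.

Set $R_0(0)=0$, and treat all undefined entries as $-\infty$. For $1\le e\le2t+1$ and $|h|\le\min\{e,m\}$, compute
$$R_e(h)=\operatorname{slide}\Big(\min\big\{m,\ \max\{R_{e-1}(h-1),\,R_{e-1}(h),\,R_{e-1}(h+1)+1\}\big\},\ h\Big).$$
Return $e(1+\nu^5\tau)$ for the first $e$ with $R_e(0)=m$, or $\infty$ if there is none. This takes $\tilde O(t^2)$ time.

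Each slide starts from a pair of prefixes that differs from a pair in the previous round by at most one point. The slide then adds at most $\nu^5\tau$ to their distance. By induction, the prefixes $(R_e(h),h)$ are at distance at most $e(1+\nu^5\tau)$. The output is therefore at least $d(X,Y)$.

For the other direction, take an optimal matching with $\gamma$ gap points and total matched distance $W$. Each matched pair is at distance at most 2. Regard the matching as a path from $(0,0)$ to $(m,0)$, and divide the path into *moves*. Each gap point is one move. Each maximal run of matched pairs is cut greedily into moves of weight at most 2.

Two consecutive moves in a run have total weight more than 2, so a run of weight $W'$ gives at most $W'+1$ moves. There are at most $\gamma+1$ runs. The number of moves is thus at most $2\gamma+1+W\le2d(X,Y)+1$.

We claim that if the path is at $(i,h)$ after $e$ moves, then $R_e(h)\ge i$. For a gap move, this follows from the recurrence and induction. For a move of matched pairs, the slide begins no earlier than the move does. It cannot stop before the move ends, because the rest of the move has weight at most $2\le\tau$.

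Consequently, if $d(X,Y)\le t$, then $R_e(0)=m$ for some $e\le2d(X,Y)+1$. This proves Lemma 2 and completes the proofs of Theorems 1 and 2.
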